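\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tD}{\widetilde{\Delta}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thma}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The stability conjecture for geodesic flows]{Hyperbolic closed geodesics and the stability conjecture for geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Riemannian or reversible Finsler metric on a closed manifold of any dimension has an Anosov geodesic flow if and only if all closed geodesics of all $C^2$ close conformal metrics are hyperbolic. This confirms a conjecture of Knieper and Schulz. It follows that $C^2$ structurally stable Riemannian geodesic flows are Anosov in every dimension, and that a $C^2$ open and dense set of metrics is Anosov or has a quasi-elliptic closed geodesic.
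\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth flow $\phi^t$ on a closed manifold $V$ whose generator $X$ has no zeros. A compact invariant set $\Lambda$ is hyperbolic if there are a continuous invariant splitting $TV|_\Lambda=E^s\oplus E^u\oplus\R X$ and constants $C,\lambda>0$ with
$$
\|D\phi^t|_{E^s}\|+\|D\phi^{-t}|_{E^u}\|\le Ce^{-\lambda t}\qquad(t\ge0).
$$
The flow is Anosov if $V$ itself is hyperbolic, and we call a metric Anosov if its geodesic flow is. Anosov metrics form a $C^2$ open set, their geodesic flows are structurally stable, and their closed geodesics are hyperbolic \cite{An67}.

Knieper and Schulz \cite{KS} proved a converse: in the space of all Finsler metrics, the $C^2$ interior of the set of metrics with only hyperbolic closed geodesics consists of Anosov metrics. Using the work of Contreras and Mazzucchelli \cite{CM}, they obtained the same for Riemannian surfaces. They conjectured it for Riemannian metrics and for reversible Finsler metrics in every dimension. We prove their conjecture, and we need only conformal perturbations. Throughout, $M$ is a closed connected manifold of dimension $n\ge2$, and metrics and conformal factors are smooth.

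\begin{thma}\label{thm:main}
A reversible Finsler metric $F$ on $M$ is Anosov if and only if there is $\eps>0$ such that all closed geodesics of all metrics $e^uF$ with $\|u\|_{C^2}<\eps$ are hyperbolic.

In particular, both among Riemannian metrics and among reversible Finsler metrics, the $C^2$ interior of the set of metrics with only hyperbolic closed geodesics is the set of Anosov metrics.
\end{thma}

The first application is the stability conjecture for geodesic flows. A Riemannian metric is $C^2$ structurally stable if its geodesic flow is orbit equivalent to that of every $C^2$ close Riemannian metric.

\begin{thma}\label{thm:stable}
A Riemannian metric on $M$ is $C^2$ structurally stable if and only if it is Anosov.
\end{thma}

For surfaces this is proved in \cite{CM}. In higher dimensions it was known for metrics without conjugate points under additional geometric assumptions, by Rifford and Ruggiero \cite{RR} and Potrie and Ruggiero \cite{PR}.

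The second application is the analogue of Newhouse's dichotomy for Hamiltonian systems \cite{Ne}. A closed geodesic is quasi-elliptic if its linearized Poincar\'e map has a non-real eigenvalue of modulus one.

\begin{thma}\label{thm:generic}
Among the Riemannian metrics on $M$, the reversible Finsler metrics on $M$, or the metrics in a conformal class of either kind, there is a $C^2$ open and dense set whose elements are Anosov or have a quasi-elliptic closed geodesic.
\end{thma}

Anosov Riemannian metrics have no conjugate points \cite{Kl}. So on a manifold that is not aspherical, for instance on $S^n$, a $C^2$ open and dense set of Riemannian metrics has a quasi-elliptic closed geodesic. The case of $S^2$ is due to Contreras and Oliveira \cite{CO}, and that of all Riemannian surfaces to \cite{CM}.

For Riemannian metrics, the hypothesis of Theorem \ref{thm:main} is known to make the closure of the closed orbits a hyperbolic set; see Contreras \cite{Co} and Lazrag, Rifford and Ruggiero \cite[Theorem 1.2]{LRR}. The problem is to show that this set is the whole unit tangent bundle $SM$. For general Hamiltonians one uses the closing lemma of Pugh and Robinson \cite{PuR}. Its proof does not apply here, because a conformal change affects every geodesic that meets its support, in both orientations. Rifford's closing lemma \cite{Ri} is in the $C^1$ topology of metrics, and the methods of \cite{CO,CM} need $SM$ to be three-dimensional. We prove the following substitute.

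\begin{thma}\label{thm:closing}
Let $F$ be a reversible Finsler metric on $M$, and let $\Lambda\ne SM$ be a hyperbolic set that contains all closed orbits of its geodesic flow. Then $\Lambda$ has a neighborhood $W$ with the following property. For every $\eps>0$ there is $u$ with $\|u\|_{C^2}\le\eps$ such that $e^uF$ has a closed geodesic whose lift to $SM$ is not contained in $W$.
\end{thma}

The starting point is that volume preservation yields closed pseudo-orbits with jumps $\eta$ and length at most $\eta^{-b}$, where $b<1$ (Section \ref{sec:short}). A curve this short leaves room for a perturbation between its self-crossings. In Section \ref{sec:optimal} we choose an extremal pseudo-orbit, whose returns in phase space are sparse. As in the work of Pugh and of Hayashi \cite{PuR,Ha}, close returns are excluded by taking shortcuts. No shortcut is available when two strands run in opposite directions, and we treat these by a lemma on symplectic cocycles (Section \ref{sec:opposite}). Section \ref{sec:closing} constructs the conformal factor, and Section \ref{sec:proofs} derives Theorems \ref{thm:main}, \ref{thm:stable} and \ref{thm:generic}.

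\begin{remark}
We do not prove the $C^2$ closing lemma for geodesic flows: Theorem \ref{thm:closing} assumes that $\Lambda$ is hyperbolic, and it does not prescribe the position of the new closed geodesic. We also note that the second theorem of \cite{KS}, on stably transitive geodesic flows of surfaces, fails in higher dimensions by the examples of de Jesus, Pi\~neyr\'ua and Roma\~na \cite{JPR}.
\end{remark}

\section{Conformal changes and approximate orbits}\label{sec:prelim}

Fix a reversible Finsler metric $F$ with unit tangent bundle $\pi:SM\to M$, geodesic flow $\phi^t$ and generator $X$; see \cite{BCS} for background. The flow is the Reeb flow of a contact form $\alpha$. It preserves a smooth volume and the symplectic bundle $\cH=\ker\alpha$. We fix Riemannian metrics on $M$ and $SM$, the latter invariant under $v\mapsto-v$, and write $d$ for their distances. The positive constants $c,C$ may change from line to line. They depend only on $F$ and on data that have been declared fixed.

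A geodesic $\gamma$ of $F_u=e^uF$, parametrized by $F$-arclength, satisfies
\begin{equation}\label{eq:EL}
\tfrac{d}{dt}\,\partial_vF-\partial_xF=du-du(\dot\gamma)\,\partial_vF .
\end{equation}
So these geodesics lift to the orbits of a vector field $X_u$ on the fixed manifold $SM$. The map $v\mapsto -v$ reverses $X_u$, and $\|X_u-X\|_{C^1}\le C\|u\|_{C^2}$.

Fix a small absolute constant $\eps_*$. We multiply $F$ by a large number and apply affine changes to the charts of a finite atlas. We may then assume the following for some $u_*>0$ and all $u$ with $\|u\|_{C^2}\le u_*$.
\begin{enumerate}[label=(N\arabic*)]
\item Every orbit $\sigma$ of $X_u$ satisfies $d(\sigma(t),\sigma(0))\ge c|t|$ and $d(\sigma(t),-\sigma(0))\ge c$ for $|t|\le100$.
\item For each $v\in SM$ there is a chart $(s,y)\in\R\times\R^{n-1}$ on the $F$-ball of radius $100$ about $\pi(v)$, with uniformly bounded derivatives, in which $v$ is $\partial_s$ at the origin. In it, the geodesics of $F_u$ have Euclidean curvature at most $\eps_*$. Those of slope at most $2$ are the graphs of the solutions of
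$$
\xi''=f_u(s,\xi,\xi'),\qquad f_u=f_0+B(s,\xi,\xi')\,du(s,\xi),\qquad\|f_u\|_{C^1}\le\eps_* .
$$
\end{enumerate}
By \eqref{eq:EL}, $B$ is smooth and maps the annihilator of $(1,\xi')$ isomorphically onto $\R^{n-1}$, with uniformly bounded inverse.

A \emph{path} is an absolutely continuous curve $x$ in $SM$, and its \emph{defect} is $w=\dot x-X(x)$. Its \emph{local defect} is the supremum of $\int|w|$ over intervals of length one. A \emph{loop} is a path on $\R/T\Z$ with $T\ge1$; distances between times on a loop are taken in this circle. Gronwall's inequality gives
\begin{equation}\label{eq:Gronwall}
d(x(t),y(t))\le e^{C|t|}\Big(d(x(0),y(0))+\Big|\int_0^t|w_x|+|w_y|\Big|\Big).
\end{equation}
It also applies to the reversed path $t\mapsto-y(-t)$. We can move an end point of a path by a small distance $\rho$, changing the path by at most $C\rho$ and only on the adjacent unit interval, where the new defect is at most $(1+C\rho)|w|+C\rho$. We call this \emph{closing a gap}.

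For a path $x$ let $\Sigma_t$ be the image under $\exp_{x(t)}$ of a ball of small fixed radius in $\cH_{x(t)}$. These are local cross sections of the flow.

\begin{lemma}\label{lem:shadow}
Let $\Lambda$ be a hyperbolic set containing all closed orbits, and put $W_a=\{v:d(v,\Lambda)<a\}$. For every small $r>0$ there are $\rho_0,\lambda,C>0$, with $C\rho_0<r/4$, such that the following holds.
\begin{enumerate}[label=(\alph*)]
\item Let $x:I\to W_{2r}$ be a path with local defect at most $\rho_0$ on a compact interval of length at least one. Then there are $z\in SM$ and an increasing function $\vartheta$ with $|\vartheta(t)-\vartheta(t')-(t-t')|\le C\int_I|w|$ and
$$
d(x(t),\phi^{\vartheta(t)}z)\le C\int_Ie^{-\lambda|t-t'|}|w(t')|\,dt' .
$$
\item A loop in $W_{2r}$ with local defect at most $\rho\in(0,\rho_0]$ lies in $W_{C\rho}$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the shadowing lemma in the form given by Perron's method; compare \cite{Pi,FH}. Subdivide the time into steps of length between $1$ and $2$, and let $P_k:\Sigma_{t_k}\to\Sigma_{t_{k+1}}$ be the Poincar\'e maps. Then $|P_k(0)|\le C\int_{t_k}^{t_{k+1}}|w|$. If $r$ and $\rho_0$ are small, the cocycle $DP_k(0)$ has a uniform exponential dichotomy, so its Green function decays exponentially. The contraction principle gives a solution of $\xi_{k+1}=P_k(\xi_k)$ with $|\xi_k|\le C\sum_le^{-\lambda|k-l|}|P_l(0)|$. The $k$-th transit time differs from $t_{k+1}-t_k$ by at most $C(|\xi_k|+\int_{t_k}^{t_{k+1}}|w|)$. This proves (a). For a loop the solution is periodic, so it gives a closed orbit, which lies in $\Lambda$.
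\end{proof}

\section{Short loops of volume preserving flows}\label{sec:short}

Put $D=\dim SM$ and $b=1-1/(6D)$. What matters in the next statement is that $b<1$. The proof uses only the invariance of the volume.

\begin{proposition}\label{prop:short}
Fix a nonempty open set $U\subset SM$. For arbitrarily small $\eta>0$ there is a loop that meets $U$, has period at most $\eta^{-b}$, and satisfies $|w|\le C\eta$.
\end{proposition}

We need a fact about directed graphs. The region growing argument goes back to Leighton and Rao \cite{LR}, and Seymour \cite{Se} obtained sharper bounds of this kind.

\begin{lemma}\label{lem:graph}
Let a directed graph have $N\ge2$ vertices, with nonnegative weights of sum at most one, and no directed cycle of length at most $L$. Then some set of vertices of weight at most $C(\log N)^2/L$ meets every directed cycle.
\end{lemma}

\begin{proof}
We may assume $L\ge100\log N$. Add $1/N$ to each weight. Let $H$ be an induced subgraph with $|H|\ge2$ and choose $v\in H$. The forward and backward balls in $H$ of radius $k_0=\lfloor L/2\rfloor$ about $v$ have only $v$ in common. So one of them has at most $(|H|+1)/2$ vertices. Let $B_k$, $k\le k_0$, be the balls in that direction. Their weights lie in $[1/N,2]$. Hence, for some $k<k_0$, the weight of $B_{k+1}\setminus B_k$ is at most $C(\log N)/L$ times that of $B_k$.

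Delete this layer and charge its weight to the vertices of $B_k$, in proportion to their weights. Every remaining cycle of $H$ lies in $B_k$ or in $H\setminus B_{k+1}$, and we repeat the procedure in both. Each time a vertex is charged, the number $|H|-1$ for its subgraph is at least halved. So it is charged at most $1+\log_2N$ times.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:short}]
Choose a cube $Q$ with closure in $U$, and coordinates $Q=[0,1)^D$ in which the volume is a multiple of Lebesgue measure. We use the maximum norm on $Q$ and ignore null sets. The first return map $G:Q\to Q$ of $\phi^1$ is a measure preserving bijection, and its return time $R$ is integrable by Kac's lemma. After closing gaps, it suffices to find for arbitrarily small $\eta$ points $x_0,\dots,x_k=x_0$ with
$$
|x_{i+1}-Gx_i|\le2\eta,\qquad\sum_{i<k}R(x_i)\le\eta^{-b}.
$$
Suppose that for all small $\eta$ there are no such points. Put $b_1=1-1/(5D)$, so that $b_1<b$.

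\emph{Step 1.} We claim that for small $\eta$ with $1/\eta\in\Z$ there are a set $E\subset Q$ with $|E|\le\eta^{b_1}$ and a measurable function $h$ on $Q$ with null level sets such that
\begin{equation}\label{eq:order}
h(y)>h(x)\quad\text{whenever }x,y\notin E\text{ and }|y-Gx|\le\eta .
\end{equation}
Divide $Q$ into cubes of side $\eta$. Sort the points $x$ with $R(x)\le\eta^{-b}$ into classes according to the cube of $x$, the cube of $Gx$, and $R(x)$. To a class with return time $k$ assign a directed path of $k$ vertices, each weighted by the measure of the class. Join the last vertex of one path to the first vertex of another if the terminal cube of the former equals or touches the initial cube of the latter.

This graph has polynomially many vertices in $1/\eta$, total weight at most $\int R$, and no cycle of length at most $\eta^{-b}$. Delete the vertices given by Lemma \ref{lem:graph}. Let $E$ be the union of $\{R>\eta^{-b}\}$ and of the classes whose paths lose a vertex. Then $|E|\le C\eta^b\log^2(1/\eta)\le\eta^{b_1}$. Number the remaining vertices by integers that increase along edges. For $x\notin E$ let $h(x)$ be the number of the first vertex of its path plus half the first coordinate of $x$. On $E$ let $h$ be the first coordinate. This proves the claim.

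\emph{Step 2.} Let $J$ be a large integer. For $1\le l\le J$ put $\eta_l=4^{l-2J}$, and let $E_l,h_l$ be given by Step 1. Start with the trivial partition $\mathcal P_0$ of $Q$. Obtain $\mathcal P_l$ by dividing each atom $S$ of $\mathcal P_{l-1}$ at a median of $h_l|_S$ into an upper half $S^+$ and a lower half $S^-$. Write $x\sim_ly$ if $x$ and $y$ lie in the same atom of $\mathcal P_l$, and put
$$
\lambda_l=|\{x:Gx\not\sim_lx\}|,\qquad
\pi_l(t)=\sup_{|v|\le t}|\{y\in Q:y+v\in Q,\ y+v\not\sim_ly\}| .
$$
Since $Q$ is convex, $\pi_l(kt)\le k\pi_l(t)$ for positive integers $k$.

Let $B=E_l\cup G^{-1}E_l\cup\{x:Gx\not\sim_{l-1}x\}$. By \eqref{eq:order}, $G$ maps $S^+\setminus B$ into $S^+$. As $G$ preserves measure, the set
$$
Z=\bigcup_S\,S^+\setminus G(S^+\setminus B)
$$
satisfies $|Z|\le|B|\le2\eta_l^{b_1}+\lambda_{l-1}$. If $x\notin B$ and $Gx\not\sim_lx$, then $x\in S^-$ and $Gx\in S^+$ for some $S$, and so $Gx\in Z$. Hence $\lambda_l\le2|B|\le2\lambda_{l-1}+4\eta_l^{b_1}$. Since $4^{b_1}>3$, induction gives $\lambda_l\le12\eta_l^{b_1}$.

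If $y\in S^+$, $y'\in S^-$ and $|y-y'|\le\eta_l$, then $y\in Z$ or $y'\in E_l$, again by \eqref{eq:order}. Therefore $\pi_l(\eta_l)\le\pi_{l-1}(\eta_l)+C\eta_l^{b_1}$. Dividing by $\eta_l$ and using subadditivity, we obtain
$$
\pi_J(\eta_J)/\eta_J\le C\sum_l\eta_l^{b_1-1}\le C\,2^{4J/(5D)} .
$$
Let $t=2^{(1-J)/D}$. Then $t\ge\eta_J$, so $\pi_J(t)\le Ct\,2^{4J/(5D)}$, which tends to zero as $J\to\infty$. On the other hand, each atom of $\mathcal P_J$ has measure $t^D/2$, while each ball of radius $t$ in $Q$ has measure at least $t^D$. Averaging over $|v|\le t$ gives $\pi_J(t)\ge2^{-D-1}$, a contradiction.
\end{proof}

\section{Optimal loops}\label{sec:optimal}

In this section and in Section \ref{sec:closing} we fix $\Lambda$ as in Theorem \ref{thm:closing}. We fix $r,\rho_0,\lambda$ as in Lemma \ref{lem:shadow}, with $r$ so small that $SM\setminus W_{2r}$ has interior points. By \eqref{eq:Gronwall} there is $\kappa>0$ such that for small $\nu$, and for every path with local defect at most $2\nu$,
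\begin{equation}\label{eq:depth}
x(t)\in W_{\nu^{1/3}},\quad|t'-t|\le\kappa\log(1/\nu)\quad\Longrightarrow\quad x(t')\in W_{\nu^{1/4}} .
\end{equation}
Put $\gamma=\min\{1,\lambda\kappa\}/4$. Fix $\beta>1$, $p>1/\gamma$ and $q$ with
$$
b(\beta+1/p)<1,\qquad1/\beta<q<1 .
$$

A loop is \emph{admissible} if it is not contained in $W_r$. By Lemma \ref{lem:shadow}(b), a loop with local defect at most $\rho_0$ is admissible as soon as it has a point outside $W_{r/4}$. For a loop $x$ of period $T$ put
$$
\nu=\|w\|_{L^p(\R/T\Z)},\qquad\Phi(x)=T^\beta\nu .
$$
The local defect of $x$ is at most $\nu$. Let $m(j)$ be the infimum of $\Phi$ over the admissible loops of period at most $j$. No closed orbit is admissible, so $m(j)>0$ by compactness. The loops of Proposition \ref{prop:short} satisfy $\Phi\le C\eta^{1-b(\beta+1/p)}$, so $m(j)\to0$.

A sequence of admissible loops $x_j$ is \emph{optimal} if $T_j\le j$ and $\Phi(x_j)/m(j)\to1$. Then $\nu_j\to0$, $T_j\to\infty$, and eventually $T_j\le\nu_j^{-1/\beta}$. We omit the index $j$ and pass to subsequences freely. In this section $o(1)$ and $O(\cdot)$ refer to $j\to\infty$.

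\begin{lemma}\label{lem:returns}
There is $\rho_1>0$ with the following property. Let $x$ be optimal, and let $k\ge2$ times divide it into arcs of length at least one, each with a point outside $W_{r/2}$. If the $k$ division points lie in a ball of radius $\rho\le\rho_1$, then
$$
k^\beta\le(1+o(1))(1+C\rho/\nu).
$$
\end{lemma}

\begin{proof}
Close the gap between the ends of the shortest arc. This gives an admissible loop with $\Phi\le(T/k)^\beta(\nu+C\rho)$, and this number is at least $m(j)$.
\end{proof}

For a loop $y$, let $N_y(\rho)$ be the largest number of times, at mutual distance at least one, whose images lie in a common closed ball of radius $\rho$. Lemma \ref{lem:returns} does not bound the returns that occur during a single stay near $\Lambda$. We remove those by shadowing.

\begin{proposition}\label{prop:sparse}
There are $c_0,C_0>0$ and an optimal sequence $x$ such that every optimal sequence $y$ with the same periods and with $\sup_td(x(t),y(t))=O(\nu)$ eventually satisfies
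\begin{equation}\label{eq:sparse}
N_y(c_0\nu)=1,\qquad N_y(\rho)\le C_0(1+\rho/\nu)^q\quad\text{for all }\rho>0 .
\end{equation}
\end{proposition}

\begin{proof}
Put $L=\log^2(1/\nu)$ and $\ell=\sqrt{\log(1/\nu)}$. We first modify an optimal sequence so that
\begin{equation}\label{eq:simple}
x([s,t])\subset W_r,\quad t-s\ge1\quad\Longrightarrow\quad t-s\le4L,\quad d(x(s),x(t))\ge\tfrac13\nu^{1-\gamma}.
\end{equation}
A \emph{passage} is a component of $x^{-1}(W_r)$. Call it bad if it is longer than $3L$, or if it contains times at distance at least one whose images are within $\frac12\nu^{1-\gamma}$. In the second case the arc between these times lies in $W_{\nu^{1/3}}$, by Lemma \ref{lem:shadow}(b). So by \eqref{eq:depth} every bad passage is longer than $\kappa\log(1/\nu)$.

Let $(s,t)$ be a bad passage. By \eqref{eq:Gronwall}, $x$ stays outside $W_{\nu^{1/5}}$ within time $2\ell+2$ of $s$ and of $t$. Shadow the passage as in Lemma \ref{lem:shadow}(a), and let $g$ be the resulting upper bound for the distance. Choose $s'\in[s+\ell,s+2\ell]$ and $t'\in[t-2\ell,t-\ell]$ that minimize $g$ on these intervals. By Young's inequality,
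\begin{equation}\label{eq:young}
\sum_{\text{bad passages}}\big(g(s')^p+g(t')^p\big)\le C\nu^p/\ell .
\end{equation}
Let $\Gamma$ be the part of the shadowing orbit that corresponds to $[s',t']$. Its length is $t'-s'+o(1)$, since $\int|w|\le T\nu\to0$. We shorten $\Gamma$ in two stages.

First suppose that $\Gamma$ is longer than $5L/2$. Fix a finite partition of $SM$ into sets of small diameter $\rho_2$. Keep the first and last $L$ units of $\Gamma$, and sample the rest at unit intervals. From the current sample point jump to the last sample point in the same set, follow $\Gamma$ for one unit of time, and repeat. Each set is used at most once. After closing the gaps we have a path of length at most $2L+C$ and local defect at most $C\rho_2$, whose defect vanishes within time $L-1$ of its ends. Replace $\Gamma$ by the orbit segment that shadows this path. For small $\rho_2$ the new segment lies in $W_{3r/2}$. Its length is at most $2L+C$, and its ends have moved by at most $Ce^{-\lambda L}\le\nu^2$.

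Next suppose that two points of $\Gamma$, at least one unit of time apart, are within $\nu^{1-\gamma}$. By Lemma \ref{lem:shadow}(b) and \eqref{eq:depth}, both are at time at least $\kappa\log(1/\nu)$ from the ends of $\Gamma$. Remove the arc between them, close the gap, and shadow again. This shortens $\Gamma$ by at least $1/2$. It moves the remaining points by at most $C\nu^{1-\gamma}$, and the ends by at most $C\nu^{1-\gamma+\lambda\kappa}\le C\nu^{1+3\gamma}$. Repeat this as long as possible, which is at most $5L$ times. The segments stay in $W_{2r}$, and in total the ends move by at most $\nu^{1+2\gamma}$.

Replace $x|_{[s',t']}$ by the final $\Gamma$, closing the two gaps on its first and last unit intervals, and do this for all bad passages. Each of them undergoes at least one shortening, so the period does not increase. By \eqref{eq:young}, the added defect has $L^p$ norm at most $C\nu\ell^{-1/p}+CT^{1/p}\nu^{1+2\gamma}=o(\nu)$. So the new sequence is optimal. Each of its arcs in $W_r$ lies in a passage that was not bad or in a modified one, and this gives the length bound in \eqref{eq:simple}. In a modified passage, an arc violating the distance bound would lie in $W_{\nu^{1/3}}$, hence in $\Gamma$, where no such arc remains. This proves \eqref{eq:simple}.

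Now let $y$ be as in the statement, and consider $k$ times counted by $N_y(\rho)$. If $\rho\le\nu^{1-\gamma}/10$, then by \eqref{eq:simple} the loop $x$ leaves $W_r$ between any two consecutive times, so $y$ leaves $W_{r/2}$. Lemma \ref{lem:returns} gives both assertions in this range. If $\nu^{1-\gamma}/10\le\rho\le\rho_1$, keep only every $\lceil4L+2\rceil$-th time. The same lemma then gives $k\le CL(\rho/\nu)^{1/\beta}\le(\rho/\nu)^q$ for large $j$. If $\rho\ge\rho_1$, use $k\le T\le\nu^{-1/\beta}$.
\end{proof}

The defect may still have size $\nu$ at a few places, which is comparable to the distance from the other strands. At such a place there is a direction in which the loop can be moved almost for free.

\begin{lemma}\label{lem:jacobi}
Let $x$ be optimal with $x(0)\to z$, and suppose that $\|w\|_{L^p(0,2)}\ge\delta\nu$ for a fixed $\delta>0$. Then there is $Y\in\cH_z\setminus\{0\}$ with $\sup_t|D\phi^tY|<\infty$. In particular $z\notin\Lambda$, so $z$ is not periodic.
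\end{lemma}

\begin{proof}
Fix $R>2$. On $[-R,R]$ the curve $\zeta(t)=\phi^{-t}(x(t))$ converges uniformly to $z$, and we view it in $T_zSM$ by means of $\exp_z$. Since $w(t)=D\phi^t(\zeta(t))\dot\zeta(t)$,
\begin{equation}\label{eq:comoving}
\|w\|_{L^p(-R,R)}=(1+o(1))\|\dot\zeta\|_R,\quad\text{where}\quad\|h\|_R^p=\int_{-R}^R|D\phi^t(z)h(t)|^p\,dt .
\end{equation}
The same formula holds for any other curve $\zeta$ that converges uniformly to $z$.

For a covector $v$ at $z$ put $v_t=v\circ D\phi^t(z)^{-1}$, and let $p'$ be the exponent dual to $p$. Suppose that $|v_t|\notin L^{p'}(\R)$ for all $v\ne0$. By monotonicity and compactness, $\|v_t\|_{L^{p'}(-R,R)}\ge|v|/\eps_R$ for all $v$, where $\eps_R\to0$. By duality, every $\xi\in T_zSM$ equals $\int_{-R}^Rh$ for some $h$ with $\|h\|_R\le\eps_R|\xi|$. Take $\xi=\int_0^2\dot\zeta$, so that $|\xi|\le C\nu$. Set $\dot\zeta$ equal to zero on $[0,2]$ and then add $h$. This preserves $\zeta(\pm R)$. It gives an admissible loop of the same period whose defect has $L^p$ norm at most
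$$
\big((1-\delta^p)^{1/p}+C\eps_R+o(1)\big)\nu .
$$
For large $R$ this contradicts optimality.

So $|v_t|\in L^{p'}(\R)$ for some $v\ne0$. Then $|v_t|$ is bounded, because it changes by a bounded factor in unit time. Moreover $v_t(X)$ is constant, hence zero. Write $v=d\alpha(Y,\cdot)$ with $Y\in\cH_z$. Then $v_t=d\alpha(D\phi^tY,\cdot)$, which proves the lemma.
\end{proof}

\begin{proposition}\label{prop:loop}
There are $c_0,C_0>0$ such that for every small $\delta>0$ there are arbitrarily small numbers $\nu>0$ and piecewise smooth admissible loops $y$ with the following properties. The loop satisfies $|w|\le C_0\nu$ and \eqref{eq:sparse}. For every $t$, either $|w|\le\delta\nu$ on $[t-10,t+10]$, or $t$ is \emph{isolated}, which means that
$$
d(y(t),y(t'))\ge\nu/\delta\quad\text{if }|t-t'|\ge1,\qquad d(y(t),-y(t'))\ge\nu/\delta\quad\text{for all }t' .
$$
\end{proposition}

\begin{proof}
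Take $x$ from Proposition \ref{prop:sparse} and divide its period into equal intervals $[t_k,t_{k+1}]$ of length between $1$ and $2$. Let $\delta_1$ be a small multiple of $\delta$, and let $K$ be a large multiple of $1/\delta$. Call $t_k$ a \emph{peak} if $\|w\|_{L^p(t_k,t_{k+1})}\ge\delta_1\nu$. There are at most $\delta_1^{-p}$ peaks. Along a subsequence they form a fixed number of groups, such that the time differences converge within each group and tend to infinity between groups. Choose a peak $s_i$ in the $i$-th group. We may assume $x(s_i)\to z_i$, and Lemma \ref{lem:jacobi} gives a vector $Y_i$ at $z_i$. Constants $C'$ may depend on $\delta$ and on these limits, but not on the number $A$ below.

Let $\chi$ be a smooth cutoff, supported in $(-1,1)$ and equal to one near zero. For $a_i\in[0,A]$, add $a_i\nu\chi(t/R)Y_i$ to the curve $\zeta(t)=\phi^{-t}(x(s_i+t))$, $|t|\le R$. Call the resulting loop $y$. The added derivative has norm at most $C'A\nu R^{1/p-1}$ in \eqref{eq:comoving}. We let $R\to\infty$ sufficiently slowly with $j$. Then $y$ is optimal and lies within $C'A\nu$ of $x$, so it satisfies \eqref{eq:sparse}. On the intervals that do not start at a peak, its defect has $L^p$ norm at most $2\delta_1\nu$.

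Choose the $a_i$ independently and uniformly at random, and fix a peak $t_k$ in the $i$-th group. Consider the times $t'$ for which $y(t')$ can come within $K\nu$ of $\pm y(t_k)$, excluding $|t'-t_k|<1$. By \eqref{eq:sparse} for $x$, they are covered by at most $C'(1+A)^q$ intervals of length two. These intervals do not meet $[s_i-R,s_i+R]$, if $R$ grows slowly. Indeed, the orbit of $z_i$ is not periodic, and no orbit contains a pair $v,-v$. So $y$ does not depend on $a_i$ on these intervals, and on each of them it stays within $C\nu$ of an orbit segment.

In a flow box, the transverse coordinate of $y(t_k)$ is an affine function of $a_i$ up to $o(\nu)$, with slope at least $\nu/C'$. So for given values of the other parameters, each interval excludes a set of $a_i$ of measure at most $C'$. The probability that some peak has such a close approach is therefore at most $C'(1+A)^q/A$. This is less than one for large $A$. We fix parameters for which there is no such approach.

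Finally, on each $[t_k,t_{k+1}]$ replace $y$ by the orbit of $y(t_k)$, with the gap to $y(t_{k+1})$ closed. The displacement and the new pointwise defect are at most $C\nu$, and at most $C\delta_1\nu\le\delta\nu$ if $t_k$ is not a peak. By \eqref{eq:Gronwall} and the choice of $K$, all times within $12$ of a peak are isolated. For small $\delta$, both parts of \eqref{eq:sparse} survive after changing $c_0$ and $C_0$ by factors that do not depend on $\delta$.
\end{proof}

\section{Separation of opposite strands}\label{sec:opposite}

The loop of Proposition \ref{prop:loop} may run close to its own reverse for a long time. A reversible perturbation acts almost equally on two such strands. So the difference of their defects must be small compared with their distance, and not only compared with $\nu$. The next lemma achieves this. The sign in it will correspond to exchanging the two strands at one end.

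\begin{lemma}\label{lem:pair}
Fix $C_1\ge1$. For every small $\eps>0$ there are $\mu>0$, $C_2\ge1$ and an integer $N$ with the following property. Let $\ell\ge N$, and let $A_0,\dots,A_{\ell-1}$ be symplectic matrices of size $2n-2$ with $\|A_k\|\le C_1$. Suppose that
$$
|\Delta_k|\le C_1,\qquad|\Delta_0|,|\Delta_\ell|\ge1/C_1,\qquad|\Delta_{k+1}-A_k\Delta_k|\le\mu .
$$
Then there are nonzero vectors $\tD_0,\dots,\tD_\ell$ with
$$
\tD_0=\Delta_0,\qquad\tD_\ell=\pm\Delta_\ell,\qquad|\tD_k|\le C_2,\qquad|\tD_{k+1}-A_k\tD_k|\le\eps|\tD_k| .
$$
\end{lemma}

\begin{proof}
\emph{Step 1.} We first solve the problem with pairs of vectors. This is akin to giving a Jacobi operator a small imaginary spectral parameter. Among all sequences with $\xi_0=\Delta_0$ and $\xi_\ell=\Delta_\ell$, minimize
$$
\sum_{k=0}^{\ell-1}|\xi_{k+1}-A_k\xi_k|^2+\mu^2\sum_{k=1}^{\ell-1}|\xi_k|^2 .
$$
The competitor $\max\{0,1-\mu\min(k,\ell-k)\}\Delta_k$ shows that the minimum is at most $C\mu$. With $v_k=\xi_{k+1}-A_k\xi_k$, the minimizer satisfies $v_{k-1}-A_k^Tv_k+\mu^2\xi_k=0$ for $0<k<\ell$. Let $J$ be the standard symplectic matrix. Put $\zeta_k=\mu^{-1}Jv_{k-1}$ for $k\ge1$, and $\zeta_0=A_0^{-1}\zeta_1$. Since $JA_k^T=A_k^{-1}J$,
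$$
\xi_{k+1}-A_k\xi_k=-\mu J\zeta_{k+1},\qquad\zeta_{k+1}-A_k\zeta_k=\mu A_kJ\xi_k,
$$
except that the last right side is zero for $k=0$. Thus $Z_k=(\xi_k,\zeta_k)$ satisfies
\begin{equation}\label{eq:Z}
|Z_{k+1}-A_kZ_k|\le C\mu|Z_k|,\qquad|Z_k|\le C\mu^{-1/2}.
\end{equation}
For small $\mu$, the numbers $|Z_k|$ and $|Z_{k+1}|$ are nonzero and comparable.

\emph{Step 2.} We seek $\tD_k=\xi_k\cos\psi_k+\zeta_k\sin\psi_k$ with $\psi_0=0$ and $\psi_\ell\in\pi\Z$. For $\psi\in\R/\pi\Z$ put
$$
r_k(\psi)=|\xi_k\cos\psi+\zeta_k\sin\psi|/|Z_k| .
$$
Let $a$ be a small multiple of $\eps$. By \eqref{eq:Z}, the required inequality holds at $k$ if
\begin{equation}\label{eq:step}
\mu+|\psi_{k+1}-\psi_k|\le a\,r_k(\psi_k).
\end{equation}
It also holds if \eqref{eq:step} is true with $r_{k+1}(\psi_{k+1})$ on the right. In that case the error is at most $Ca|\tD_{k+1}|$, and hence at most $Ca|\tD_k|$.

Let $S_k\subset\R/\pi\Z$ be the compact set of angles that can be reached from $\psi_0=0$ by steps \eqref{eq:step}. Since $r_0(0)\ge c\sqrt\mu$, we have $|S_1|\ge ca\sqrt\mu$ for small $\mu$. We claim that
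\begin{equation}\label{eq:growth}
|S_{k+1}|\ge\min\big\{3\pi/4,\ (1+a/48)(|S_k|-10\mu/a)\big\}.
\end{equation}
The function $r_k^2$ is a nonnegative quadratic form of trace one in $(\cos\psi,\sin\psi)$. If $\psi^*$ is a minimum point, then $r_k(\psi)\ge|\sin(\psi-\psi^*)|/\sqrt2$. Translate $\psi^*$ to zero, and let $S'\subset(0,\pi)$ be the part of $S_k$ at distance at least $5\mu/a$ from zero. Then $|S'|\ge|S_k|-10\mu/a$. For each $\psi\in S'$, the set $S_{k+1}$ contains the interval about $\psi$ of radius $\frac a4\min(\psi,\pi-\psi)$.

We may assume $0<|S'|\le3\pi/4$. The interval $[\pi/16,15\pi/16]$ then contains a set of measure at least $\pi/8$ outside $S'$. If $S'$ meets this interval, we gain measure at least $a\pi/64\ge a|S'|/48$ inside it. Otherwise, by symmetry, half of $S'$ lies in $(0,\pi/16)$. The largest point of this part is at least $|S'|/2$, and we gain at least $a|S'|/8$ to its right. This proves \eqref{eq:growth}.

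Choose $\mu$ so small that $a\sqrt\mu$ is much larger than $\mu/a^2$. Then $|S_{k+1}|\ge\min\{3\pi/4,(1+a/100)|S_k|\}$ for $k\ge1$. So $|S_k|\ge3\pi/4$ for all $k\ge N_0$, where $N_0$ depends only on $a$ and $\mu$. The same holds for the sets reached backwards from $\psi_\ell=0$ by steps of the second kind. If $\ell\ge N=2N_0$, the forward and backward sets meet. Lift the resulting sequence of angles to $\R$. All steps have $r_k(\psi_k)>0$ or $r_{k+1}(\psi_{k+1})>0$, so the vectors $\tD_k$ are nonzero, and \eqref{eq:Z} bounds them.
\end{proof}

\section{Closing geodesics by conformal perturbations}\label{sec:closing}

A \emph{link} for $u$ is an orbit segment $\sigma$ of $X_u$, of length between $1/2$ and $3$, together with a target point in $SM$. Its \emph{error} $m$ is the distance from the end of $\sigma$ to the target. In a finite family of links, let $\rho_{ij}$, $i\ne j$, be the distance in $SM$ from the middle third of $\sigma_i$ to $\sigma_j\cup(-\sigma_j)$. The projections of the links to $M$ are allowed to cross.

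\begin{lemma}\label{lem:realize}
Fix $C_3\ge1$ and $q<1$. For every $\eps\in(0,u_*/2]$ there is $\theta>0$ with the following property. Let $\|u\|_{C^2}\le u_*/2$ and $0<\nu\le\theta$. Suppose that a finite family of links for $u$ satisfies, for all $i\ne j$ and $\rho>0$,
\begin{gather}
m_i\le C_3\nu,\qquad\#\{l\ne i:\rho_{il}\le\rho\}\le C_3(1+\rho/\nu)^q,\label{eq:count}\\
m_i+m_j\le\theta\rho_{ij}.\label{eq:ratio}
\end{gather}
Then there is $u'$ with $\|u'\|_{C^2}\le\eps$ such that, for every $i$, an orbit segment of $X_{u+u'}$ joins the initial point of $\sigma_i$ to its target and stays within $Cm_i$ of $\sigma_i$.
\end{lemma}

\begin{proof}
If $m_i>0$, then $\rho_{ij}\ge m_i/\theta$ for all $j\ne i$, and dyadic summation gives
\begin{equation}\label{eq:sum}
\sum_{j\ne i}\frac{m_i}{\rho_{ij}}\le C\sum_{k\ge0}\theta\,2^{-k}\Big(1+\frac{2^{k+1}m_i}{\theta\nu}\Big)^q\le C\theta^{1-q}.
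\end{equation}
Let $K$ be a large multiple of $1/\eps$, and let $\theta$ be small in terms of $K$. Put $h_i=Km_i$.

We treat the links of positive error in order of decreasing error. At step $i$ we add a function $u_i$ with $\|u_i\|_{C^2}\le C/K$, and replace $\sigma_i$ by an orbit segment within $Cm_i\le h_i$ of it that ends at the target. The support of $u_i$ will lie within $h_i$ of a subset of $\pi\sigma_i$ whose distance from the projections of all other current segments is at least $10h_i$. Later segments and supports stay within $h_j\le h_i$ of $\pi\sigma_j$. So the supports are disjoint, no step affects the other segments, and $u'=\sum u_i$ is as required.

Consider step $i$ and write $m=m_i$, $h=h_i$. All current segments are orbits of the current vector field. By \eqref{eq:ratio}, the $j$-th one and its reverse are at distance at least $\rho_{ij}/2$ from the middle third of $\sigma_i$. In the chart (N2) at the initial point of $\sigma_i$, the curve $\pi\sigma_i$ is the graph of a function $\xi_i$. Let $I$ be an $s$-interval of length $1/10$ in the center of its middle third.

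We claim that the set of $s\in I$ at which this graph is within $20h$ of the $j$-th projected segment has measure at most $Ch/\rho_{ij}$. Let $s_0$ be in this set. If the other segment has slope at least one at the nearby point, the claim is clear, since both curves are almost straight. Otherwise that segment extends to a geodesic which is the graph of some $\xi_j$. The difference $\xi=\xi_j-\xi_i$ satisfies
$$
|\xi''|\le\eps_*(|\xi|+|\xi'|),\qquad|\xi(s_0)|\le Ch,\qquad|\xi'(s_0)|\ge c\rho_{ij},
$$
where the last inequality uses $h\le K\theta\rho_{ij}$. Hence $|\xi(s)|\ge c\rho_{ij}|s-s_0|-Ch$ on $I$, and the claim follows.

By \eqref{eq:sum}, there is a set $\Omega\subset I$ of measure at least $1/20$ over which the graph is $20h$ away from all other projected segments. Choose a smooth function $\chi$ with values in $[0,1]$, equal to one on $\Omega$, supported within $ch$ of $\Omega$, and with $|\chi^{(k)}|\le Ch^{-k}$ for $k=1,2$. For $a_0,a_1\in\R^{n-1}$, solve
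$$
\xi''=f_u(s,\xi,\xi')+\chi(s)(a_0+a_1s)
$$
with the initial data of $\xi_i$. Let $s_1$ be the $s$-coordinate of the target. The Gram matrix of $1$ and $s$ for the measure $\chi\,ds$ has an inverse bounded by an absolute constant. Since $\eps_*$ is small, the derivative of $(a_0,a_1)\mapsto(\xi(s_1),\xi'(s_1))$ is close to a fixed linear isomorphism. So we can reach the target with $|a_0|+|a_1|\le Cm$, and then $\|\xi-\xi_i\|_{C^1}\le Cm$.

Let $\psi$ be a fixed cutoff, equal to one near zero and with small support. Put
$$
u_i(s,y)=\psi\big(|y-\xi(s)|/h\big)\;k(s)\cdot(y-\xi(s)),
$$
where $k(s)$ is determined by $B(s,\xi,\xi')\big(k\cdot(dy-\xi'ds)\big)=\chi(s)(a_0+a_1s)$. Then the graph of $\xi$ is a geodesic of the new metric, and $u_i$ has the required support. The first three derivatives of $\xi$ are bounded, because $\|f_u\|_{C^1}\le\eps_*$ and $m/h\le1$. Hence $|k^{(l)}|\le Cmh^{-l}$ for $l=0,1,2$, and $\|u_i\|_{C^2}\le Cm/h=C/K$.
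\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closing}]
We take $W=W_{r/2}$ and may assume $\eps\le u_*$. The constants $C_1$ and $C_3$ for Lemmas \ref{lem:pair} and \ref{lem:realize} will depend only on fixed data. We choose the other constants in the following order, where $\ll$ means smaller by a sufficiently large fixed factor.
\begin{itemize}
\item $\theta_2$ is given by Lemma \ref{lem:realize} for $\eps/2$, and $\eps_1\ll\min\{\theta_2,\eps\}$.
\item $\theta_1\le\min\{\theta_2,1\}$ is given by Lemma \ref{lem:realize} for $\eps_1$.
\item $\mu,C_2,N$ are given by Lemma \ref{lem:pair} for $\eps_1$.
\item $C_2\tau\ll\theta_1$, and $\tau'=\tau e^{-CN}$ with $C$ large.
\item $\delta\ll\min\{\theta_1\tau',\mu\tau\}$.
\end{itemize}
Let $y$ be a loop from Proposition \ref{prop:loop}, with $\nu$ small in terms of all of these. By \eqref{eq:sparse} and (N1),
\begin{equation}\label{eq:unique}
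d(y(t_1),y(t_2))\le c_0\nu\quad\Longrightarrow\quad|t_1-t_2|\le C\nu .
\end{equation}

\emph{Step 1: the doubled arcs.} Let $\mathcal D$ be the set of pairs $(t,t')$ with $d(y(t),-y(t'))\le\tau\nu$. Such times are not isolated, so $|w|\le\delta\nu$ within distance $10$ of them. By \eqref{eq:Gronwall}, $d(y(t+s),-y(t'-s))\le C\tau\nu$ for $|s|\le6$. By \eqref{eq:unique}, any pair $(t+s,t'')\in\mathcal D$ with $|s|\le6$ then has $t''=t'-s+O(\nu)$.

Divide $\mathcal D$ into the classes generated by joining points at distance at most $5$ in the maximum norm. Project each class to the first factor and fill in the gaps of length at most $5$. By the preceding remark, the resulting connected sets are at mutual distance at least $4$. On each such set $I$ there is a continuous function $t\mapsto t^*$, of slope close to $-1$, with
$$
-y(t^*)\in\Sigma_t,\qquad d(y(t),-y(t^*))\le C\tau\nu .
$$
By (N1), $t^*$ is never close to $t$. Hence $I$ is not the whole circle, and exchanging the two factors maps each class to a different class. The interval of that class agrees with $I^*=\{t^*:t\in I\}$ up to $O(\nu)$.

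Choose one class from each exchanged pair, and call its interval $I$ a \emph{bar} if its length is at least $N$. The intervals $I$ and $I^*$, taken over all bars, are at mutual distance at least $3$. At an end point $t$ of a bar we have $d(y(t),-y(t^*))\ge\tau\nu$, by continuity. Moreover,
\begin{equation}\label{eq:inbar}
d(y(t),-y(t'))\le\tau'\nu\quad\Longrightarrow\quad t\in I\cup I^*\text{ for some bar }I .
\end{equation}
Indeed, the defect is at most $\delta\nu$ as long as the pair $(t+s,t'-s)$ stays in $\mathcal D$. By \eqref{eq:Gronwall}, it therefore stays there for $|s|\le N+1$.

\emph{Step 2: separation along a bar.} Divide a bar by times $t_0<\dots<t_\ell$ into equal steps of length between $1$ and $2$, where $\ell\ge N$. Identify $\Sigma_{t_k}$ with a neighborhood of zero in $\R^{2n-2}$, using the exponential map and a uniformly bounded symplectic basis of $\cH_{y(t_k)}$. Let $\Delta_k$ be the coordinate of $-y(t_k^*)$, and let $P_k:\Sigma_{t_k}\to\Sigma_{t_{k+1}}$ be the Poincar\'e map. Both $|P_k(0)|$ and $|P_k(\Delta_k)-\Delta_{k+1}|$ are at most $C\delta\nu$.

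Since $P_k$ preserves $d\alpha$, there is a bounded symplectic matrix $A_k$ with $DP_k=A_k+O(\nu)$ on the ball of radius $\nu$. Hence $|\Delta_{k+1}-A_k\Delta_k|\le C\delta\nu$. Apply Lemma \ref{lem:pair} to the vectors $\Delta_k/(\tau\nu)$ and scale back. We obtain vectors $\tD_k$ with $|\tD_k|\le C_2\tau\nu$ and
\begin{equation}\label{eq:mult}
|\tD_{k+1}-A_k\tD_k|\le\eps_1|\tD_k| .
\end{equation}
Put $p_k^\pm=\frac12(\Delta_k\pm\tD_k)\in\Sigma_{t_k}$. Whichever sign occurs in the lemma,
\begin{equation}\label{eq:ends}
\{p_k^+,p_k^-\}=\{y(t_k),-y(t_k^*)\}\qquad\text{for }k=0\text{ and }k=\ell .
\end{equation}

\emph{Step 3: the first perturbation.} We form two kinds of links for $u=0$. Each link has an associated time interval $J$. Divide the complement of all the intervals $I$ and $I^*$ into intervals $J$ of length between $1$ and $2$. For each of them, take the orbit segment of length $|J|$ that starts at the initial point of $y|_J$, with the end point of $y|_J$ as target. Call these links \emph{single}. For each step $J=[t_k,t_{k+1}]$ of a bar, take the orbit segment from $p_k^-$ to $\Sigma_{t_{k+1}}$, with target $p_{k+1}^-$.

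The error of a link and its distance from $y|_J$ are at most $C\sup_J|w|$ if it is single, and at most $CC_2\tau\nu$ otherwise. Thus \eqref{eq:count} follows from \eqref{eq:sparse} and \eqref{eq:Gronwall}.

We check \eqref{eq:ratio} with $\theta_1$. We may assume $\rho_{ij}\le\sqrt\nu$. Let $t\in J_i$ and $t'\in J_j$ correspond to points that realize $\rho_{ij}$, and put $\rho=d(y(t),\pm y(t'))$ with the corresponding sign. The time $t$ is at least $1/4$ away from the ends of $J_i$. If the sign is positive, then $|t-t'|\ge1$ by (N1). There are three cases.
\begin{enumerate}
\item Suppose that $|w|>\delta\nu$ somewhere on $J_i\cup J_j$. Then $t$ or $t'$ is isolated, so $\rho\ge\nu/\delta$ and $(m_i+m_j)/\rho_{ij}\le C\delta$.
\item Suppose that $|w|\le\delta\nu$ on $J_i\cup J_j$ and $\rho\ge c_0\nu/2$. Then the ratio is at most $CC_2\tau$.
\item In the remaining case the sign is negative, by \eqref{eq:unique}. If $t$ were in a bar $I$, then $t'$ would be within $C\nu$ of $t^*$, by \eqref{eq:unique}, and so in the interior of $I^*$. If $t'$ were in a bar $I$, then $t$ would be within $C\nu$ of $I^*$. Both are impossible, since no $J$ overlaps $I^*$. So both links are single. By \eqref{eq:inbar}, $\rho\ge\tau'\nu$, and the ratio is at most $C\delta/\tau'$.
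\end{enumerate}
Lemma \ref{lem:realize} gives $u_1$ with $\|u_1\|_{C^2}\le\eps_1$ for which all these links reach their targets.

\emph{Step 4: the second perturbation.} Regard the corrected segments as links for $u_1$ with error zero. For each step $[t_k,t_{k+1}]$ of a bar, add the orbit segment of $X_{u_1}$ from $p_k^+$ to $\Sigma_{t_{k+1}}$, with target $p_{k+1}^+$. The Poincar\'e map $P_k'$ of $X_{u_1}$ sends $p_k^-$ to $p_{k+1}^-$, and $DP_k'=A_k+O(\eps_1)$ on the ball of radius $\nu$. By \eqref{eq:mult}, the error of the new link is at most
$$
C\,|P_k'(p_k^+)-P_k'(p_k^-)-\tD_{k+1}|\le C\eps_1|\tD_k| .
$$
The two links over $[t_k,t_{k+1}]$ are orbits of the same vector field, which is bounded in $C^1$. So their distance is at least $c|\tD_k|$, and \eqref{eq:ratio} holds for this pair with $\theta_2$.

The bounds of Step 3 for errors and for distances from $y$ remain valid, so \eqref{eq:count} holds. Any other pair that contains a new link falls under case (1) or (2), since in case (3) both links are single. For all remaining pairs both errors vanish. Lemma \ref{lem:realize} gives $u_2$ with $\|u_2\|_{C^2}\le\eps/2$ such that, for $u=u_1+u_2$, all links reach their targets.

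By \eqref{eq:ends}, the projected segments fit together in pairs at their ends, with the same tangent line and from opposite sides. Since $F_u$ is reversible, they form a finite union of closed geodesics of $F_u$. Their lifts, taken with both orientations, pass within $C\nu$ of every point of $y$. As $y$ is admissible, one of these lifts leaves $W_{r/2}$.
\end{proof}

\section{Hyperbolic closed geodesics and the Anosov property}\label{sec:proofs}

Let $c$ be a prime closed geodesic of length $\ell$. Let $\cJ=-\nabla_t^2-R$ be its Jacobi operator on normal vector fields. In the Finsler case this is formed with the osculating inner product along $\dot c$. For $\omega\in S^1$, let $\lambda_1(\omega)\le\lambda_2(\omega)\le\dots$ be the eigenvalues of $\cJ$ on complex fields with $\xi(t+\ell)=\omega\xi(t)$. As in Bott's theory \cite{Bo}, they are continuous in $\omega$, and $\omega$ is an eigenvalue of the linearized Poincar\'e map if and only if some $\lambda_k(\omega)$ vanishes.

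Since $F$ is reversible, $c$ has only finitely many self-intersections. Let $\chi:\R/\ell\Z\to[0,1]$ be smooth and vanish near them. In tubular coordinates $(t,y)$, cut off the function $\frac12\chi(t)|y|^2$ at a very small distance from $c$. We obtain a function $u_\chi$ with $\|u_\chi\|_{C^2}\le C$, where $C$ does not depend on $c$ or $\chi$. For $z\in\R$, the curve $c$ is a geodesic of $e^{zu_\chi}F$, and by the second variation formula its Jacobi operator is
\begin{equation}\label{eq:shift}
\cJ+z\chi .
\end{equation}
As $\chi\to1$ in $L^1$, the $k$-th eigenvalue of this operator tends to $\lambda_k(\omega)+z$, uniformly for bounded $z$.

For Riemannian metrics the next statement is \cite[Theorem 1.2]{LRR}. We give a short proof that includes the Finsler case.

\begin{proposition}\label{prop:hyperbolic}
Suppose that all closed geodesics of all $F_u$ with $\|u\|_{C^2}<\eps$ are hyperbolic. Then the closure $\Lambda$ of the closed orbits of $F$ is a hyperbolic set.
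\end{proposition}

\begin{proof}
Choose $z_0>0$ with $Cz_0<\eps$. Suppose that $|\lambda_k(\omega)|<z_0$ for some closed geodesic. For $\chi$ close to one, the $k$-th eigenvalue of \eqref{eq:shift} changes sign as $z$ runs through $[-z_0,z_0]$. So it vanishes for some $z$, contrary to the hypothesis. Thus $|\lambda_k(\omega)|\ge z_0$ for all $k$ and $\omega$.

Using roots of unity $\omega$, we get $\|\cJ\xi\|_{L^2}\ge z_0\|\xi\|_{L^2}$ for periodic fields along every iterate of a closed geodesic. Hence this holds for compactly supported fields along the complete geodesic. By continuity it holds along every geodesic whose lift lies in $\Lambda$. If $\xi$ is a normal Jacobi field along such a geodesic, with $\xi$ and $\nabla_t\xi$ bounded, and if $\psi$ is a cutoff, then $\|\cJ(\psi(t/a)\xi)\|_{L^2}=O(a^{-1/2})$ as $a\to\infty$. So $\xi=0$.

Thus no nonzero vector of $\cH|_\Lambda\cong(TSM/\R X)|_\Lambda$ has a bounded orbit. The flow on $\Lambda$ is chain recurrent, because closed orbits are dense in it. By the theorem of Churchill, Franke and Selgrade \cite{CFS}, a compact invariant set with these two properties is hyperbolic.
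\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The Anosov property is open and implies that closed orbits are hyperbolic. Conversely, assume the hypothesis of Proposition \ref{prop:hyperbolic}. If $\Lambda=SM$, then $F$ is Anosov. Otherwise the proof of Theorem \ref{thm:closing} gives $u$, with $\|u\|_{C^2}$ as small as we wish, and a closed orbit $c_1$ of $X_u$ that leaves $W_{r/2}$.

For $0\le s\le1$, all closed orbits of $X_{su}$ and their iterates are nondegenerate. So $c_1$ continues to closed orbits $c_s$ of $X_{su}$ for $s$ near one. By the first variation formula, the $F_{su}$-length $\ell_s$ of $c_s$ satisfies $|\partial_s\ell_s|\le\|u\|_{C^0}\ell_s$. The lengths stay bounded, so compactness and nondegeneracy extend the family to all $s\in[0,1]$.

The function $s\mapsto\max_td(c_s(t),\Lambda)$ is continuous. It vanishes at $s=0$ and is at least $r/2$ at $s=1$. But each $c_s$ is a loop for $X$ with local defect at most $C\|u\|_{C^2}\le\rho_0$. By Lemma \ref{lem:shadow}(b), the function takes no value in $[r/4,2r)$. This is a contradiction.

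The last assertion follows because conformal changes preserve both classes of metrics.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
If a metric is not Anosov, Theorem \ref{thm:main} gives an arbitrarily close conformal metric with a closed geodesic $c$ such that some $\lambda_k$ has a zero. The function $\lambda_k$ is not constant, since the Poincar\'e map has finitely many eigenvalues. So there are arbitrarily small $z$ such that $\lambda_k+z$ takes both signs and $-z$ is not an eigenvalue of $\cJ$ for $\omega=\pm1$. For $\chi$ close to one, the operator \eqref{eq:shift} then has a $k$-th eigenvalue that takes both signs, and it has no kernel for $\omega=\pm1$.

For the metric $e^{zu_\chi}F$, the geodesic $c$ is therefore nondegenerate and persists under $C^2$ small changes of the metric. The signs of the eigenvalues are determined by the second variation of length, which depends continuously on the metric in the $C^2$ topology. So for all nearby metrics the $k$-th eigenvalue vanishes at some $\omega\ne\pm1$, and the continuation of $c$ is quasi-elliptic.
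\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Anosov metrics are structurally stable \cite{An67}. Conversely, let $\mathcal U$ be a $C^2$ open set of Riemannian metrics with orbit equivalent geodesic flows. Metrics all of whose closed geodesics are nondegenerate are dense \cite{An82}, and they have only countably many closed geodesics. So the same is true of every metric in $\mathcal U$. By Theorem \ref{thm:main}, it suffices to show that no metric in $\mathcal U$ has a non-hyperbolic closed geodesic.

Suppose that $c$ is one. Some $\lambda_k$ is then arbitrarily small at suitable roots of unity. By \eqref{eq:shift} and the intermediate value theorem, we can pass to a metric $g\in\mathcal U$ for which $c$ has a nonzero periodic normal Jacobi field $\xi$. Let $m$ be the least positive integer for which $m\ell$ is a period of $\xi$. Nonzero Jacobi fields have isolated zeros. So we may assume that $c(0)$ is not a self-intersection, and that $\xi(0),\xi(\ell),\dots,\xi((m-1)\ell)$ are nonzero and distinct.

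Take a variation of $c$ through geodesics, with parameter $s$ and variation field $\xi$. In Fermi coordinates $(t,y)$, $|t|\le a$, near $c(0)$, its passages are the graphs $y=s\xi(t+i\ell)+O(s^2)$, $0\le i\le m$. Join the last passage to the first by a cutoff in $t$. This gives closed curves $c_s$ that are geodesics except on one arc. On this arc the curvature vector is $s^2\kappa(t,s)$, where $\kappa$ is smooth and supported in $|t|\le a/2$.

Let $s$ range over $[s_0,(1+a)s_0]$ and put $\hat y=y/s_0$. In the coordinates $(t,\hat y)$, the exceptional arcs sweep out a strip. As $s_0\to0$ it converges smoothly to the embedded strip $\{(t,\sigma\xi(t)):1\le\sigma\le1+a\}$. For small $a$, it stays a fixed distance from the other passages.

The arcs are geodesics of $e^{2u}g$ if the normal component of $\operatorname{grad}u$ along them is $s^2\kappa$. Write $u=s_0^3\hat u(t,\hat y)$. Then this condition prescribes the derivatives of $\hat u$ along a field of hyperplanes on the strip. The hyperplanes converge smoothly to $\{t=\text{const}\}$, and the data are bounded in $C^\infty$. Each hyperplane meets the tangent plane of the strip in a line transverse to the arcs. We integrate along these lines, starting from $\hat u=0$ on one arc. The remaining prescribed derivatives are transverse to the strip, so they can be realized by an extension. This gives $\hat u$, bounded in $C^2$, that vanishes near $|t|=a$ and is supported close to the strip.

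Hence $\|u\|_{C^2}=O(s_0)$. For small $s_0$ the metric $e^{2u}g$ lies in $\mathcal U$ and has uncountably many closed geodesics $c_s$, a contradiction.
\end{proof}

\end{document}
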